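\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}[1]{{\rm E}\left\{#1\right\}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\def\bproof{\noindent{\em Proof. }}
\def\eproof{\hfill$\Box$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{\bf Sharp Waist Inequalities for Minimal Varieties:\\
Gaussian Measure, Balls, and Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract}---Klartag proved that the $r$-neighborhood of the zero set of a
holomorphic map has at least the Gaussian measure of the $r$-neighborhood of an
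affine subspace at the same distance from the origin. He asked for a proof
without stochastic processes, and he asked what role the complex structure
plays, naming minimal surfaces as a challenge. In this paper, we show that the
inequality holds for minimal varieties of every dimension and codimension, with
arbitrary singularities, and that equality holds only for planes. We then prove
a stronger, local inequality for compactly supported measures. It covers the
volume in every centered ball if the codimension is at most three, and the area
on every centered sphere for hypersurfaces in $\R^n$, $n\ge3$. In codimension
$m\ge2$, it covers the weights $(R^2-|x|^2)_+^{\alpha}$ with
$\alpha\ge(m-3)/2$. This strengthens Klartag's theorem in the holomorphic case
as well. In codimension at most three, it also extends the sharp area bound of
Alexander--Hoffman--Osserman and Brendle--Hung to neighborhoods of every radius.
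The proof averages over rotations to obtain a solution of an ultrahyperbolic
equation with a signed source, and then applies a mean value identity of
\'Asgeirsson type.
\end{quote}

\section{Introduction}\label{sec:intro}

Lower bounds on the size of minimal submanifolds are basic tools in geometric
measure theory, in complex analysis, and in the study of concentration of
measure. The classical example is a consequence of the monotonicity formula: a
$k$-dimensional minimal submanifold through the center of a ball has at least
the area of a flat disk through the center. The same is true of a minimal
submanifold at a prescribed distance from the center, if it is compared with a
flat disk at that distance. This was shown for surfaces by Alexander, Hoffman,
and Osserman \cite{AO,AHO}, and in all dimensions by Brendle and Hung \cite{BH}.

Waist inequalities, on the other hand, concern the measure of the
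$r$-neighborhood of a set for every $r>0$. They do not follow from area bounds,
because the normal disks of a curved submanifold overlap. Gromov \cite{Gromov}
proved that every continuous map $\R^n\to\R^m$ has a fiber whose neighborhoods
have at least the Gaussian measure of those of a linear subspace of codimension
$m$. Klartag \cite{Klartag} showed that for a holomorphic map the fiber through
the origin has this property. More generally, he compared each nonempty fiber
with an affine subspace at the same distance from the origin.

Klartag's theorem has two restrictions. First, the set must be
complex-analytic, although the limit case $r\to0$ holds for all minimal
submanifolds by \cite{BH}. His proof uses stochastic localization and depends on
the fact that holomorphic functions preserve complex martingales. He asks for a
proof without stochastic processes \cite[Sec.~1]{Klartag}. He also asks about
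the role of the complex structure, and notes that carrying his construction over
to real submanifolds is a challenge even for minimal surfaces
\cite[Sec.~3]{Klartag}. Second, the measure must be Gaussian, although the limit
case holds in every ball. This restriction is substantial for continuous maps:
Akopyan and Karasev \cite{AK} showed that Gromov's theorem fails, for $m\ge2$,
for a wide class of compactly supported radial measures.

We address both restrictions. Theorem~\ref{th:gauss} establishes the Gaussian
inequality for a class of sets that contains the support of every stationary
varifold. It also gives a formula for the deficit and determines the equality
case. Our main result, Theorem~\ref{th:main}, replaces the Gaussian measure by
the marginal on $\R^n$ of the uniform measure on a sphere in $\R^N$. For sets of
codimension $m$ and $n\ge3$, it allows every $N\ge n+m-1$. The Gaussian measure
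is a mixture of these marginals, so this inequality is the stronger one. The
case $N=n+2$ is the uniform measure on a ball, and $N=n$ is the uniform measure
on a sphere. We do not settle the case of the ball in codimension four or more.

Several ingredients are known. The Laplacian bound for the distance from a
minimal submanifold goes back to the comparison of Heintze and Karcher
\cite{HK}. Its formulation by test functions, in arbitrary codimension, follows
Ambrosio and Soner \cite{AS} and White \cite{White}. Combining a Laplacian bound
with the heat equation is the method of Cheeger and Yau \cite{CY}, and Thompson
\cite{Thompson} used such bounds for moment and concentration estimates on the
distance from Brownian motion to a submanifold. Theorem~\ref{th:gauss} is a
short application of these ideas. Neighborhoods of submanifolds that are
critical for a \emph{weighted} volume are treated in \cite{AK}.

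The heat equation cannot give Theorem~\ref{th:main}, since the measures there
are not mixtures of Gaussian ones. We use instead a version with remainder of
\'Asgeirsson's mean value theorem \cite{Asg}, see also \cite[Sec.~7.3]{Hor}. The
decisive point is that the kernel of the remainder is radially monotone in one
of its two variables.

\medskip
\noindent{\bf Notation.} Throughout, $1\le k\le n-1$ and $m\triangleq n-k$. The
open ball of radius $R$ about the origin of $\R^n$ is $B_R$, the standard
Gaussian measure on $\R^n$ is $\gamma_n$, and $\E{\cdot}$ denotes expectation.
For a nonempty set $Z\subset\R^n$, we write
$Z_r\triangleq\{x:\operatorname{dist}(x,Z)<r\}$. A $k$-plane is an affine
subspace of dimension $k$. The trace of a symmetric matrix $A$ on a linear
subspace $S$ is $\tr_S A$. The vector $e$ is a fixed unit vector of $\R^m$.

\medskip
\noindent{\bf Outline.} Section~\ref{sec:prelim} introduces minimal sets and
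their distance functions. Section~\ref{sec:gauss} treats the Gaussian measure.
In Section~\ref{sec:mean}, we derive the mean value identity and analyze its
kernel. Section~\ref{sec:main} contains the main theorem and its consequences.

\section{Framework and Preliminary Results}\label{sec:prelim}

\subsection{Minimal Sets}

The only property of minimal submanifolds that we need is the maximum
principle. The following sets are the $(k,0)$ sets of \cite{White}.

\begin{definition}\label{def:min}
Suppose $\Omega\subset\R^n$ is open. A nonempty, relatively closed set
$Z\subset\Omega$ is said to be \emph{$k$-minimal in $\Omega$} if the following
holds. Whenever $f$ is $C^2$ near $p\in Z$ and $f|_Z$ has a local maximum at
$p$, the sum of the $k$ smallest eigenvalues of $\nabla^2f(p)$ is nonpositive.
\end{definition}

Recall that a $k$-varifold in $\Omega$ is a Radon measure $V$ on pairs $(x,S)$,
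where $x\in\Omega$ and $S$ is a $k$-dimensional linear subspace. It is
\emph{stationary} if $\int\operatorname{div}_S\xi(x)\,dV(x,S)=0$ for every $C^1$
vector field $\xi$ with compact support in $\Omega$. By its support we mean that
of its marginal on $\Omega$. Every properly immersed minimal submanifold defines
a stationary varifold. The next proposition is known \cite{White}, and we
include the short proof.

\begin{proposition}\label{pro:examples}
A nonempty support of a stationary $k$-varifold is $k$-minimal. A nonempty zero
set of a holomorphic map from an open subset of $\C^{\nu}$ to $\C^{c}$,
$1\le c<\nu$, is $2(\nu-c)$-minimal.
\end{proposition}

\bproof Let $Z$ be the support, and suppose the condition fails for $f$ at $p$.
After subtracting $f(p)+|x-p|^4$, we may assume that $f(p)=0$ and that the
maximum is strict. Choose a small closed ball $B$ about $p$ and $\delta>0$ such
that $\tr_S\nabla^2f>0$ on $B$ for all $S$, and $f\le-2\delta$ on
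$Z\cap\partial B$. Let $\theta$ be smooth and nondecreasing, zero on
$(-\infty,-\delta]$ and positive elsewhere. Let
$\xi\triangleq\chi\,\theta(f)\nabla f$, where the cutoff $\chi$ is supported in
the interior of $B$ and equals one near $Z\cap B\cap\{f\ge-\delta\}$. On
$Z\cap B$,
\[
 \operatorname{div}_S\xi=\theta'(f)\,|\nabla_Sf|^2+\theta(f)\tr_S\nabla^2f\ge0,
\]
with strict inequality near $p$. This contradicts stationarity.

In the holomorphic case, each point of the zero set lies on an irreducible
component of complex dimension $j\ge\nu-c$. This component is area-minimizing
\cite[5.4.19]{Federer}, and hence is the support of a stationary $2j$-varifold.
If the $2j$ smallest eigenvalues of a matrix have a nonpositive sum, so do the
$2(\nu-c)$ smallest. \eproof

\subsection{The Squared Distance}

Let $Z$ be $k$-minimal in $\Omega$. For $x\in\R^n$ we set
\[
 d(x)\triangleq\operatorname{dist}(x,Z),\qquad \eta(x)\triangleq d(x)^2,\qquad
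 d_0\triangleq d(0).
\]
The function $\eta(x)-|x|^2$ is an infimum of affine functions and is therefore
concave. We use the standard facts on second derivatives of concave functions
\cite[Secs.~6.3, 6.4]{EG}. They show that the distribution $\Delta\eta$ is a
signed Radon measure with nonpositive singular part. Moreover, $\eta$ has a
second-order Taylor expansion at almost every point, and the trace of its
Hessian is the density of the absolutely continuous part of $\Delta\eta$. We
define the signed measure
\begin{equation}\label{eq:mu}
 \mu\triangleq 2m\,dx-\Delta\eta .
\end{equation}
It vanishes if $Z$ is a $k$-plane.

\begin{lemma}\label{lem:laplace}
The measure $\mu$ is nonnegative on every open set $O$ all of whose points have
a nearest point of $\overline Z$ that lies in $\Omega$.
\end{lemma}

\bproof Suppose $\eta$ has a second-order expansion at $x\in O$, with Hessian
$A$. It suffices to show that $\tr A\le2m$. Let $p\in Z$ be a point nearest to
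$x$, and let $\varphi$ be the Taylor polynomial minus $\varepsilon|\cdot-x|^2$.
Then $\varphi\le\eta\le|\cdot-p|^2$ near $x$, with equality at $x$. Hence all
eigenvalues of $\nabla^2\varphi=A-2\varepsilon I$ are at most $2$. Furthermore,
for $z\in Z$ near $p$,
\[
 \varphi(z+x-p)\le\eta(z+x-p)\le|x-p|^2=\varphi(x).
\]
By Definition~\ref{def:min}, the $k$ smallest eigenvalues of $A-2\varepsilon I$
have a nonpositive sum. Thus $\tr A-2n\varepsilon\le2m$, and we let
$\varepsilon\to0$. \eproof

For a smooth function $h$ on $[0,\infty)$, put
$(Lh)(s)\triangleq4s\,h''(s)+2m\,h'(s)$. The Laplacian of $w\mapsto h(|w|^2)$ on
$\R^m$ is $(Lh)(|w|^2)$.

\begin{lemma}\label{lem:chain}
Suppose $h$ is smooth on $[0,\infty)$. Then, as distributions on $\R^n$,
\begin{equation}\label{eq:chain}
 \Delta\big(h(\eta)\big)=(Lh)(\eta)-h'(\eta)\,\mu .
\end{equation}
\end{lemma}

\bproof The function $\eta$ is locally Lipschitz and satisfies
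$|\nabla\eta|^2=4\eta$ almost everywhere. By mollification,
$\int\zeta\,d(\Delta\eta)=-\int\nabla\zeta\cdot\nabla\eta\,dx$ for every
Lipschitz $\zeta$ with compact support. Taking $\zeta=\chi\,h'(\eta)$ with a
test function $\chi$ gives
$\Delta(h(\eta))=h'(\eta)\Delta\eta+4\eta\,h''(\eta)$. Now insert \eqref{eq:mu}.
\eproof

\section{Gaussian Measure of Neighborhoods}\label{sec:gauss}

Fix $r>0$. For $t>0$ and $w\in\R^m$, define
\[
 h_t(|w|^2)\triangleq\gamma_m\big\{y:|w+\sqrt t\,y|<r\big\}.
\]
The right-hand side solves the heat equation, so that $2\partial_th_t=Lh_t$. The
Poisson expansion of the noncentral chi-square law gives
\[
 h_t(s)=\sum_{j\ge0}e^{-s/2t}\,\frac{(s/2t)^j}{j!}\,c_j,\qquad
 c_j\triangleq\Pr\big\{\chi^2_{m+2j}<r^2/t\big\}.
\]
Since $c_j$ is strictly decreasing, $h_t$ is smooth and $h_t'<0$ on
$[0,\infty)$. Let $p_\tau$ denote the centered Gaussian density on $\R^n$ with
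covariance matrix $\tau I$.

\begin{theorem}\label{th:gauss}\emph{(Waist Inequality for Minimal Sets I)}
Suppose $Z$ is $k$-minimal in $\R^n$, and $P$ is a $k$-plane at distance $d_0$
from the origin. Then, for every $r>0$,
\begin{equation}\label{eq:deficit}
 \gamma_n(Z_r)-\gamma_n(P_r)
 =\frac12\int_0^1\!\!\int_{\R^n}\big|h'_{1-\tau}(\eta)\big|\,p_\tau\,d\mu\,d\tau
 \;\ge\;0 .
\end{equation}
Equality $\gamma_n(Z_r)=\gamma_n(P_r)$ holds for some $r>0$ if and only if $Z$
is a $k$-plane.
\end{theorem}

\bproof By Lemma~\ref{lem:laplace}, $\mu\ge0$ on $\R^n$. With
$v_t\triangleq h_t(\eta)$, Lemma~\ref{lem:chain} yields
\[
 \Delta v_t-2\partial_tv_t=|h_t'(\eta)|\,\mu .
\]
Both $v_t$ and $\partial_tv_t$ are bounded, locally uniformly in $t>0$. Hence we
may test this identity against $p_\tau$, using increasing cutoffs and monotone
convergence on the right-hand side. Since $2\partial_\tau p_\tau=\Delta p_\tau$,
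the function $\Phi(\tau)\triangleq\int v_{1-\tau}\,p_\tau\,dx$ satisfies
\[
 \Phi'(\tau)=\frac12\int\big|h'_{1-\tau}(\eta)\big|\,p_\tau\,d\mu,
 \qquad 0<\tau<1 .
\]
As $\tau\to0$, we have $\Phi(\tau)\to h_1(d_0^2)=\gamma_n(P_r)$. As $\tau\to1$,
the function $v_{1-\tau}$ tends to one on $\{d<r\}$ and to zero on $\{d>r\}$.
The level set $\{d=r\}$ is Lebesgue null, because $|\nabla d|=1$ almost
everywhere on $\{d>0\}$. Thus $\Phi(\tau)\to\gamma_n(Z_r)$, which proves
\eqref{eq:deficit}.

In the case of equality, $\mu=0$, since the integrand in \eqref{eq:deficit} is
strictly positive. Then $\eta(x)-\frac mn|x|^2$ is harmonic and grows at most
quadratically, so $\eta$ is a polynomial of degree at most two. Its set of
minima $Z$ is therefore an affine subspace, and $\Delta\eta=2m$ shows that the
codimension is $m$. The converse follows from the rotation invariance of
$\gamma_n$. \eproof

\noindent{\bf Remarks.} By Proposition~\ref{pro:examples},
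Theorem~\ref{th:gauss} contains \cite[Theorem~1.1]{Klartag}, apart from the
trivial case in which the comparison set is a point. The proof uses no
stochastic process, and it shows that the inequality needs no complex structure.
It does not produce the localization process of \cite{Klartag} on a real minimal
submanifold, and we make no claim about the existence of that process.

\section{A Mean Value Identity with Monotone Kernel}\label{sec:mean}

\subsection{Spherical Marginals}

\begin{definition}
For integers $N\ge j\ge1$ and $R>0$, the measure $\sigma_R^{j,N}$ is the law of
the first $j$ coordinates of a uniformly distributed point on the sphere of
radius $R$ about the origin of $\R^N$.
\end{definition}

For $N>j$, this measure has a density proportional to
$(R^2-|x|^2)_+^{(N-j-2)/2}$. Here and below, $s_+^{\beta}$ means $s^\beta$ for
$s>0$ and zero otherwise. In particular, $\sigma_R^{n,n+2}$ is uniform on $B_R$,
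whereas $\sigma_R^{n,n}$ is uniform on $\partial B_R$.

Suppose $N\ge n+m-1$. Let $(U,V)\in\R^n\times\R^m$ have the law
$\sigma_R^{n+m,N+2}$, and let $\tau$ be uniform on $(0,1)$ and independent of
$(U,V)$. We denote by $K$ the density of $(\sqrt\tau\,U,\sqrt{1-\tau}\,V)$. Up
to a positive constant factor,
\begin{equation}\label{eq:kernel}
 K(x,y)=\int_0^1\tau^{-n/2}(1-\tau)^{-m/2}
 \Big(R^2-\frac{|x|^2}{\tau}-\frac{|y|^2}{1-\tau}\Big)_+^{(N-n-m)/2}d\tau .
\end{equation}
The infimum of $|x|^2/\tau+|y|^2/(1-\tau)$ over $\tau$ is $(|x|+|y|)^2$. Hence
\begin{equation}\label{eq:support}
 K(x,y)=0\qquad\text{if }|x|+|y|\ge R .
\end{equation}

\begin{proposition}\label{pro:mean}
Suppose $N\ge n+m-1$, and $X$ and $Y$ have the laws $\sigma_R^{n,N}$ and
$\sigma_R^{m,N}$, respectively. Then every smooth function $F$ on
$\R^n\times\R^m$ satisfies
\begin{equation}\label{eq:mean}
 \E{F(X,0)}-\E{F(0,Y)}
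 =\frac{R^2}{2N}\iint K\,(\Delta_x-\Delta_y)F\;dx\,dy .
\end{equation}
\end{proposition}

\bproof By scaling, we may take $R=1$. Polynomials are dense in $C^2$ on a
closed ball, so we may assume that $F$ is a homogeneous polynomial. Both sides
vanish if its degree is zero or odd. Let the degree be $2j\ge2$. For independent
standard Gaussian vectors $G\in\R^n$ and $G'\in\R^m$, integration by parts gives
\[
 \frac{d}{d\tau}\E{F(\sqrt\tau\,G,\sqrt{1-\tau}\,G')}
 =\frac12\E{\big((\Delta_x-\Delta_y)F\big)(\sqrt\tau\,G,\sqrt{1-\tau}\,G')}.
\]
Integrate this over $0<\tau<1$. For a homogeneous polynomial of degree $2j$ on
$\R^N$, the standard Gaussian mean equals
$c_{N,j}\triangleq N(N+2)\cdots(N+2j-2)$ times the mean over the unit sphere,
with $c_{N,0}\triangleq1$. We apply this fact in $\R^N$ to the two boundary
terms, and in $\R^{N+2}$ to the integrand, whose degree is $2j-2$. Since
$c_{N,j}=N\,c_{N+2,j-1}$, we obtain \eqref{eq:mean}. \eproof

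\subsection{Monotonicity of the Kernel}

\begin{lemma}\label{lem:kernel}
Suppose that $N\ge n+m$, or that $N=n+m-1$ and $n\ge3$. Then, for every $x\ne0$,
the kernel $K(x,y)$ is a nonincreasing function of $|y|>0$.
\end{lemma}

\bproof If $N\ge n+m$, the exponent in \eqref{eq:kernel} is nonnegative, and the
integrand itself is nonincreasing in $|y|$.

Now let $N=n+m-1$, so that the exponent is $-1/2$. Take $R=1$, and put
$a\triangleq|x|$ and $b\triangleq|y|$. In view of \eqref{eq:support}, it
suffices to consider $0<a<1$ and $0<b<1-a$. Define $\ell\in(0,\log(1/a))$ by
\[
 2a\cosh\ell=1+a^2-b^2 .
\]
As $\ell$ decreases with $b$, we have to show that $K$ is nondecreasing in
$\ell$. With $\tau=a\exp(u)$,
\[
 \tau(1-\tau)\Big(1-\frac{a^2}{\tau}-\frac{b^2}{1-\tau}\Big)
 =-\tau^2+(1+a^2-b^2)\tau-a^2=2a\tau(\cosh\ell-\cosh u).
\]
Put $p\triangleq(m-1)/2$ and $q\triangleq(n-2)/2$. Omitting positive factors
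that do not depend on $\ell$, we obtain
\[
 K\propto\int_{-\ell}^{\ell}
 \frac{\exp(-qu)\,\big(1-a\exp(u)\big)^{-p}}{\sqrt{\cosh\ell-\cosh u}}\,du
 \propto\int_0^\ell\frac{g(u)}{\sqrt{\cosh\ell-\cosh u}}\,du ,
\]
where, by the binomial series,
\[
 g(u)\triangleq\sum_{j\ge0}\beta_j\cosh\big((j-q)u\big),\qquad
 \beta_j\triangleq\frac{p(p+1)\cdots(p+j-1)}{j!}\,a^j\ge0 .
\]
The substitution $\sinh(u/2)=\sinh(\ell/2)\sin\phi$ turns this into
\[
 K\propto\int_0^{\pi/2}\frac{g(u)}{\cosh(u/2)}\,d\phi .
\]
For fixed $\phi$, the variable $u$ increases with $\ell$. It therefore remains
to show that $g(u)/\cosh(u/2)$ is nondecreasing on $[0,\log(1/a))$.

If $|\lambda|\ge1/2$, the ratio $\cosh(\lambda u)/\cosh(u/2)$ is nondecreasing
for $u\ge0$, because $\lambda\tanh(\lambda u)\ge\frac12\tanh(u/2)$. For odd $n$,
this covers every term of $g$. For even $n$, we have $n\ge4$, so that $q\ge1$ is
an integer, and the only term not covered is $j=q$. We combine it with the term
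$j=q-1$. With $C\triangleq\cosh(u/2)\ge1$,
\[
 \frac{\beta_q+\beta_{q-1}\cosh u}{\cosh(u/2)}
 =\frac{\beta_q-\beta_{q-1}}{C}+2\beta_{q-1}C .
\]
This is nondecreasing in $C\ge1$ provided that $\beta_q\le3\beta_{q-1}$. Since
$m\le n-1$, we have $p\le q$, and thus
$\beta_q=\beta_{q-1}\,a\,(p+q-1)/q\le2\beta_{q-1}$. \eproof

\section{Neighborhoods in Balls and on Spheres}\label{sec:main}

\subsection{The Local Waist Inequality}

Only the part of $Z$ inside $B_{R+r}$ influences the set
$Z_r\cap\overline{B_R}$. The next theorem requires minimality of this part only.

\begin{theorem}\label{th:main}\emph{(Waist Inequality for Minimal Sets II)}
Suppose that $N\ge n+m$, or that $N=n+m-1$ and $n\ge3$. Let $R,r>0$, let $Z$ be
$k$-minimal in $B_{R+r}$, and let $P$ be a $k$-plane at distance $d_0$ from the
origin. Then
\begin{equation}\label{eq:main}
 \sigma_R^{n,N}(Z_r)\;\ge\;\sigma_R^{n,N}(P_r).
\end{equation}
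\end{theorem}

\bproof Let $X$ and $Y$ be as in Proposition~\ref{pro:mean}. The component of
$X$ normal to $P$ has the law of $Y$, so that
\begin{equation}\label{eq:flat}
 \sigma_R^{n,N}(P_r)=\Pr\{|d_0e+Y|<r\}.
\end{equation}
Fix $r'\in(0,r)$ and a smooth function $\Psi:\R^m\to[0,1]$ that is radial,
nonincreasing in the radius, and zero for $|w|\ge r'$. We intend to show that
\begin{equation}\label{eq:goal}
 \E{\Psi(d(X)e)}\ge\E{\Psi(d_0e+Y)} .
\end{equation}
Letting $\Psi$ increase to the indicator function of $\{|w|<r\}$ and using
\eqref{eq:flat} then gives \eqref{eq:main}.

We average over the orthogonal group, with its Haar probability measure, and
define
\[
 h(|w|^2,y)\triangleq\int_{O(m)}\Psi(Qw+y)\,dQ,\qquad w,y\in\R^m .
\]
The right-hand side is smooth, and it is radial in $w$. Hence $h$ is smooth on
$[0,\infty)\times\R^m$. We write $h'$ and $Lh$ for derivatives in the first
argument. The Laplacians of $\Psi(Qw+y)$ in $w$ and in $y$ coincide, so that
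$Lh=\Delta_yh$. Now set
\[
 F(x,y)\triangleq h(\eta(x),y).
\]
Then $F(x,0)=\Psi(d(x)e)$. By the rotation invariance of $\Psi$ and $Y$, we also
have $\E{F(0,Y)}=\E{\Psi(d_0e+Y)}$.

Let $0<\varepsilon<r-r'$, and let $F_\varepsilon$ be the convolution of $F$, in
the variable $x$, with a nonnegative mollifier $\rho_\varepsilon$ supported in
$B_\varepsilon$. The function $F_\varepsilon$ is smooth. Applying
Lemma~\ref{lem:chain} for each fixed $y$, we find
\[
 (\Delta_x-\Delta_y)F_\varepsilon(x,y)
 =-\int\rho_\varepsilon(x-x')\,h'(\eta(x'),y)\,d\mu(x').
\]
Proposition~\ref{pro:mean} and Fubini's theorem yield
\begin{equation}\label{eq:remainder}
 \E{F_\varepsilon(X,0)}-\E{F_\varepsilon(0,Y)}
 =\frac{R^2}{2N}\int_{B_R}\int\rho_\varepsilon(x-x')\,J\big(x,\eta(x')\big)\,d\mu(x')\,dx,
\end{equation}
where
\[
 J(x,s)\triangleq-\frac{\partial}{\partial s}\int K(x,y)\,h(s,y)\,dy .
\]
This is defined for almost every $x$, since $K$ is integrable. We need two
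properties of $J$.

First, $J\ge0$. Indeed, $\int K(x,y)\,h(|w|^2,y)\,dy$ is the convolution of
$K(x,\cdot)$ and $\Psi$, evaluated at $w$. By Lemma~\ref{lem:kernel}, both
factors are nonnegative superpositions of indicator functions of centered balls.
The volume of the intersection of two balls is nonincreasing in the distance
between their centers. Hence the convolution is nonincreasing in $|w|$.

Second, $J(x,s)=0$ if $\sqrt s>r'+R-|x|$. This follows from \eqref{eq:support},
because $h(s,y)=0$ for $\sqrt s\ge r'+|y|$. Consequently, the integrand in
\eqref{eq:remainder} vanishes unless
\[
 |x'|+d(x')\le|x|+\varepsilon+r'+R-|x|<R+r .
\]
For a point of the open set $\{x':|x'|+d(x')<R+r\}$, all nearest points of
$\overline Z$ lie in $B_{R+r}$. By Lemma~\ref{lem:laplace}, $\mu$ is nonnegative
on this set.

It follows that the right-hand side of \eqref{eq:remainder} is nonnegative.
Since $F_\varepsilon\to F$ locally uniformly as $\varepsilon\to0$, we obtain
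\eqref{eq:goal}. \eproof

\subsection{Consequences}

\begin{corollary}\label{cor:ball}
Suppose $Z$ is $k$-minimal in $B_{R+r}$, and $P$ is a $k$-plane at distance
$d_0$ from the origin.
\begin{itemize}
\item[(i)] If $m\le3$, then $\vol(Z_r\cap B_R)\ge\vol(P_r\cap B_R)$.
\item[(ii)] If $m=1$ and $n\ge3$, then the area of $Z_r\cap\partial B_R$ is at
least the area of $P_r\cap\partial B_R$.
\item[(iii)] If $m\ge2$ and $\alpha\ge(m-3)/2$, then
\[
 \int_{Z_r}(R^2-|x|^2)_+^{\alpha}\,dx\;\ge\;\int_{P_r}(R^2-|x|^2)_+^{\alpha}\,dx .
\]
\end{itemize}
\end{corollary}

\bproof For (i), take $N=n+2$, and note that $m=3$ implies $n\ge4$. For (ii),
take $N=n$. In (iii) we have $n\ge3$, and $N=n+m-1$ gives the exponent
$\alpha_0\triangleq(m-3)/2$. The proof of Theorem~\ref{th:main} applies
unchanged, with the same $Z$, to every radius smaller than $R$. For
$\alpha>\alpha_0$, the statement then follows from the beta integral
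\[
 (R^2-|x|^2)_+^{\alpha}\propto\int_0^{R^2}(s-|x|^2)_+^{\alpha_0}\,
 (R^2-s)^{\alpha-\alpha_0-1}\,ds .
\]
\eproof

\noindent{\bf Remarks.} All these inequalities are sharp for every value of $R$,
$r$, and $d_0$, since planes are $k$-minimal. If $Z$ is $k$-minimal in all of
$\R^n$, we may integrate over $R$. The comparison then holds for every radially
nonincreasing density if $m\le3$, and for every rotation-invariant measure if
$m=1$ and $n\ge3$. In every codimension, $\gamma_n$ is a mixture of the measures
$\sigma_R^{n,N}$, so that Theorem~\ref{th:main} implies the inequality of
Theorem~\ref{th:gauss}.

For smooth submanifolds, the limit $r\to0$ in (i) recovers the area bound of
\cite{BH} in codimension at most three. The limit in (ii) shows that, for
hypersurfaces, the excess in that bound can only grow with the radius. We write
$\mathcal H^k$ for $k$-dimensional area and $\omega_k$ for the volume of the
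unit ball of $\R^k$.

\begin{corollary}\label{cor:area}
Suppose $Z$ is a smooth, properly embedded minimal hypersurface in $\R^{k+1}$,
$k\ge2$. Then the function
\[
 R\mapsto\mathcal H^k(Z\cap B_R)-\omega_k\,(R^2-d_0^2)_+^{k/2}
\]
is nondecreasing.
\end{corollary}

\bproof Let $A$ be a closed annulus about the origin. Integrating
Corollary~\ref{cor:ball}(ii) over the radius gives
$\vol(Z_r\cap A)\ge\vol(P_r\cap A)$. The set $Z_r\cap A$ is covered by the
normal segments of length $2r$ centered at the points of $Z\cap A_r$. The
Jacobian of this parametrization tends to one uniformly as $r\to0$. Dividing by
$2r$ and passing to the limit, we obtain
$\mathcal H^k(Z\cap A)\ge\mathcal H^k(P\cap A)$. Now let $A$ increase to
$\{R_1<|x|<R_2\}$. \eproof

\noindent{\bf Example.} Let $0<r<1$. Suppose $f$ is a holomorphic function on
the ball of radius $1+r$ in $\C^{\nu}$, $\nu\ge2$, with $f(0)=0$. Its zero set
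is $(2\nu-2)$-minimal. By Corollary~\ref{cor:ball}(i), the points within
distance $r$ of a zero of $f$ fill at least the fraction $1-(1-r^2)^{\nu}$ of
the unit ball, with equality for $f(z)=z_1$. Similarly, by
Corollary~\ref{cor:ball}(ii) and Archimedes' formula for the area of a zone, the
$r$-neighborhood of a properly immersed minimal surface through the origin of
$\R^3$ covers at least the fraction $r$ of the unit sphere.

\section{Conclusion}\label{sec:conc}

We studied the measure of neighborhoods of minimal varieties, and we
strengthened Klartag's Gaussian waist inequality in two directions. First, we
replaced complex-analytic sets by arbitrary sets that obey the maximum principle
of minimal submanifolds. The proof is deterministic and identifies planes as the
only extremal sets. Second, we replaced the Gaussian measure by compactly
supported spherical marginals, under a purely local hypothesis. This gave sharp
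inequalities in balls for codimension at most three, on spheres for
hypersurfaces, and with explicit weights in every codimension. Whether the
inequality for the unweighted ball holds in codimension four and higher remains
open.

\end{document}
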